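\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem*{Theo}{Theorem}
\newtheorem{Lem}{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}
\title[Factorial series of divisor sums]{A measure of linear independence
for factorial series of divisor sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $Q$ be an integral polynomial in $n$ and finitely many shifted divisor
sums $\sigma_j(n+h)$. We show unconditionally that $\sum_{n\geq 1}Q/n!$ is
rational only if it telescopes. If $\sigma_0$ does not occur, we also
obtain an effective measure. In particular, for every $k\geq 1$ a
non-trivial integral linear form of height $B$ in $1$, $e$ and the numbers
$\sum_{n\geq1}\sigma_j(n)/n!$, $1\leq j\leq k$, has modulus at least
$\exp(-\exp((\log B)^{1/2+o(1)}))$.
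\end{abstract}
\maketitle

MSC-Index: 11J72, 11J82, 11A25, 11N36

\medskip

Write $\sigma_k(n)=\sum_{d|n}d^k$. Erd\H{o}s and Kac \cite{EK} asked
whether all the numbers $S_k=\sum_{n\geq 1}\sigma_k(n)/n!$ are irrational.
For $k\leq 2$ see \cite{EK,ES}. Schlage-Puchta \cite{SP} and Friedlander,
Luca and Stoiciu \cite{FLS} settled the case $k=3$, and derived the general
case from Schinzel's conjecture H and from the prime tuples conjecture,
respectively. The largest exponent for which we know of a published
unconditional proof is $k=4$, due to Pratt \cite{Pratt}. Deajim and Siksek
\cite{DS} gave a criterion for the linear independence of
$1,S_1,\ldots,S_k$ under conjecture H. We shall go beyond the irrationality
of $S_k$ in two respects, without any hypothesis. We admit as numerators
arbitrary polynomials in shifted divisor sums, which in general are not
multiplicative, and we prove an effective measure of linear independence.

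Let $\cR$ be the ring of integral polynomials in the variables $x$ and
$y_{j,h}$, $j,h\geq 0$. For $Q\in\cR$ let $Q[n]$ be the value of $Q$ at
$x=n$, $y_{j,h}=\sigma_j(n+h)$, and put
\[
S(Q)=\sum_{n\geq 1}\frac{Q[n]}{n!}.
\]
Let $\tau$ be the substitution $x\mapsto x+1$, $y_{j,h}\mapsto y_{j,h+1}$.
We say that $Q$ {\em telescopes} if $Q=xU-\tau U$ for some $U\in\cR$. In
this case $Q[n]/n!=U[n]/(n-1)!-U[n+1]/n!$, so $S(Q)=U[1]$ is an integer.
Let $\cR_k$ be the set of polynomials of total degree at most $k$ in $x$
and the $y_{j,h}$ with $j,h\leq k$. The height $\hgt(F)$ of a polynomial
$F$ is the largest modulus of a coefficient, and $\|\theta\|$ is the
distance from $\theta$ to $\Z$.

\begin{Theo}
Suppose that $Q\in\cR_k$, $k\geq 1$, does not telescope.
\begin{enumerate}
\item The number $S(Q)$ is irrational.
\item If none of the variables $y_{0,h}$ occurs in $Q$, and
$B\geq\max(16,\hgt(Q))$, then
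\[
\|S(Q)\|\geq\exp\Big(-\exp\big(C\sqrt{\log B\,\log\log B}\,\big)\Big),
\]
where $C$ is effectively computable and depends only on $k$.
\end{enumerate}
\end{Theo}

For $U\neq 0$ the polynomial $xU-\tau U$ has positive degree in $x$, so the
theorem applies to every $Q\neq 0$ which is free of $x$. Thus $1$, $e$,
$S_0,S_1,S_2,\ldots$, together with all other series whose numerator is a
monomial in the $\sigma_j(n+h)$, such as $\sum\sigma_k(n^2+n)/n!$, are
linearly independent over $\Q$. Moreover,
\[
|b+b_0e+b_1S_1+\dots+b_kS_k|\geq
\exp\Big(-\exp\big(C\sqrt{\log B\,\log\log B}\,\big)\Big)
\]
for $B\geq 16$ and all integers $b,b_0,\ldots,b_k$, not all zero, of modulus
at most $B$. One expects a lower bound which is a power of $B$, and one
expects $S_k$ to be transcendental. We prove neither of these statements.

The proof compares the tails of the series near $n/p$ for many small
integers $p$. The idea of combining dilated tails so that their first terms
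cancel is not ours. Tao and Ter\"av\"ainen \cite{TT} used it for
$\sum\omega(n)/2^n$, and we claim no priority for its application to the
bare irrationality of $S_k$. For us the cancellation comes from a
non-linear auxiliary polynomial in the tails and the divisor sums,
constructed by Siegel's lemma as is usual in transcendence theory. Linear
combinations of tails whose coefficients are polynomials in arithmetic
quantities occur in \cite{SP2}, and the factorization $n+h=h(1+n/h)$ is
used as in \cite{FLS,SP}. For numerators $Q\in\Z[x]$ see \cite{HT}.

\begin{proof}
All implied constants are effective and depend at most on $k$, unless
otherwise stated.

Call a polynomial in $\cR$ {\em reduced} if each of its non-constant
monomials contains one of the variables $y_{j,0}$. Modulo the additive
group of telescoping polynomials we have $\tau U\equiv xU$. Hence
$x^l\equiv(x+1)^{l-1}$ for $l\geq 1$, and
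$x^l\,\tau(Y)\equiv x(x-1)^lY$ for every monomial $Y$ in the $y_{j,h}$. By
repeated use of these rules, every $Q\in\cR_k$ is congruent to a reduced
polynomial in $\cR_{2k}$ of height $\ll\hgt(Q)$, which is free of the
$y_{0,h}$ if $Q$ is. This changes $S(Q)$ by an integer. If the result is a
constant $c$, then $c\neq 0$ and $S(Q)\equiv ce\pmod 1$. Both claims then
follow from the bound $\|ce\|\gg c^{-2}$, which holds for all integers
$c\neq0$ by Euler's continued fraction for $e$. After changing $k$ and $B$
we may therefore assume that $Q\in\cR_k$ is reduced and not constant, and
that $\hgt(Q)\leq B$.

We need to know that shifted divisor sums do not nearly satisfy an
algebraic equation of small degree. The algebraic independence of the
unshifted functions is classical, cf.\ \cite{BS}. If $D!^2|n$ and
$1\leq h\leq D$, then $1+n/h$ is an integer coprime to $D!$. We write
$a(n)$ for the vector with coordinates
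\[
a_{j,h}(n)=\sigma_j(1+n/h).
\]

\begin{Lem}
\label{lem:indep}
There are effective constants $c_1=c_1(k)\in(0,1]$ and $N_1=N_1(k)$, and
for each $D\geq 1$ a constant $N_2(k,D)$, with the following property.
Suppose that the integers $D\geq1$, $N$ and the set $J$ satisfy one of the
conditions
\begin{enumerate}
\item[(a)] $J=\{1,\ldots,k\}$, $N\geq N_1$ and
$D\leq c_1\log N/\log\log N$;
\item[(b)] $J=\{0,\ldots,k\}$ and $N\geq N_2(k,D)$.
\end{enumerate}
Let $G\neq 0$ be an integral polynomial in $X$ and $a_{j,h}$, $j\in J$,
$1\leq h\leq D$, of total degree at most $D$ and of degree $g$ in $X$. Then
there is an $n\in[N,2N]$ with $D!^2|n$ and $|G(n,a(n))|\geq N^{g-1}$.
\end{Lem}

\begin{proof}
Put $y_{j,h}(n)=\sigma_{-j}(1+n/h)$ and
\[
F(x,y)=G\big(Nx,\,((1+Nx/h)^jy_{j,h})_{j,h}\big).
\]
Then $G(n,a(n))=F(n/N,y(n))$, and $F$ has degree at most $\Delta=(k+1)D$.
Choose a monomial $a^\alpha$ whose coefficient in $G$ has degree $g$ in
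$X$. As $N\geq D$, the coefficient of $y^\alpha$ in $F$ is a polynomial in
$x$ whose leading coefficient has modulus at least $N^g$. So it suffices to
show that every real polynomial $F$ of degree at most $\Delta$ and of
height $1$ satisfies
\begin{equation}
\label{eq:max}
M(F):=\max_{N\leq n\leq 2N,\ D!^2|n}|F(n/N,y(n))|\geq N^{-1}.
\end{equation}

Define $\psi:\C^k\to\C^k$ by $\psi_j(u)=\prod_{i=1}^k(1+u_i^j)$,
$1\leq j\leq k$. For distinct primes $q_i$ we have
$\sigma_{-j}(q_1\cdots q_k)=\psi_j(1/q_1,\ldots,1/q_k)$. The homogeneous
part of lowest degree of the Jacobian of $\psi$ is
$\det(ju_i^{j-1})\neq 0$. Hence the image of the closed unit polydisc under
$\psi$ contains a closed polydisc $\mathcal D$ of positive radius, which
depends only on $k$.

Assume (a), and put $\Lambda=(\log N)^D\leq N^{c_1}$. We use repeatedly that
a polynomial of degree $O(D)$ in $O(D)$ variables has at most $e^{O(D)}$
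terms. Let $\mathcal Q$ consist of the $k^2\Delta+kD$ smallest primes
exceeding $D$. By Chebyshev's estimate they are less than $\log^2N$, so
$A=(D!\prod_{q\in\mathcal Q}q)^2\leq\Lambda^{O(1)}$. Put
\[
f_j(m)=\sum_{d|m,\ (d,A)=1}d^{-j}.
\]
For a monomial $y^\alpha=y_{j_1,h_1}\cdots y_{j_t,h_t}$ with $t\leq\Delta$
define
\[
\mu_\alpha=\sum_{\substack{d_1,\ldots,d_t\leq 3N\\ (d_1\cdots d_t,A)=1}}
\frac{\rho(d_1,\ldots,d_t)}{d_1^{j_1}\cdots d_t^{j_t}}\geq 1,
\]
where $\rho(d_1,\ldots,d_t)$ is the density of the set of integers $n$ with
$d_i|n+h_i$ for all $i$. This set is either empty or a residue class to a
modulus coprime to $A$. It therefore contains $\rho W+O(1)$ of any $W$
consecutive members of a residue class modulo $A$. If these members lie in
$[N,2N]$, then, since all $j_i\geq 1$, summation over them gives
\begin{equation}
\label{eq:moment}
\frac1W\sum_n\prod_{i=1}^tf_{j_i}(n+h_i)
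=\mu_\alpha+O\Big(\frac{(1+\log 3N)^\Delta}{W}\Big).
\end{equation}

Let $F^*$ arise from $F$ by multiplying the coefficient of each
$x^ly^\alpha$ by $\mu_\alpha$, so that $\hgt(F^*)\geq 1$. Let $\Phi(x,u)$
arise from $F^*$ by substituting $y_{j,h}=\psi_j(u_{1,h},\ldots,u_{k,h})$.
Then $\deg\Phi\leq k^2\Delta$, and $|F^*|\leq e^{O(D)}\hgt(\Phi)$ on
$\{|x|\leq 1\}\times\mathcal D^D$. We bound the Taylor coefficients of
$F^*$ at the centre of this polydisc by Cauchy's inequalities, and expand
again around the origin. This gives
$\hgt(F^*)\leq e^{O(D)}\hgt(\Phi)$, and so
\begin{equation}
\label{eq:Phiheight}
\hgt(\Phi)\geq e^{-O(D)}.
\end{equation}

Let $\xi\in[1,\frac32]$, and let $q_{i,h}$, $1\leq i\leq k$,
$1\leq h\leq D$, be distinct elements of $\mathcal Q$. Consider the residue
class modulo $A$ defined by $D!^2|n$, by
$n+h\equiv q_{i,h}\pmod{q_{i,h}^2}$ for all $i,h$, and by $q^2|n$ for the
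remaining $q\in\mathcal Q$. All primes in $\mathcal Q$ exceed $D$, so in
this class
\[
y_{j,h}(n)=\psi_j(1/q_{1,h},\ldots,1/q_{k,h})\,f_j(n+h).
\]
We average $F(n/N,y(n))$ over the first $W=\lceil\sqrt N\,\rceil$ members
$n\geq\xi N$ of the class. They satisfy
$n/N-\xi\leq\Lambda^{O(1)}N^{-1/2}$, and they lie in $[N,2N]$ if $c_1$ is
small. As $y_{j,h}(n)\leq 1+\log 3N$, replacing $n/N$ by $\xi$ causes an
error of at most $\Lambda^{O(1)}N^{-1/2}$. From (\ref{eq:moment}) we obtain
\begin{equation}
\label{eq:Phivalue}
\big|\Phi\big(\xi,(1/q_{i,h})_{i,h}\big)\big|
\leq M(F)+\Lambda^{O(1)}N^{-1/2}.
\end{equation}

Write $\Phi=\sum_\gamma\Phi_\gamma z^\gamma$, where $z=(x,u)$, and choose
$\beta$ such that $|\Phi_\beta|(\log N)^{|\beta|}$ is maximal. By
(\ref{eq:Phiheight}) we have $|\Phi_\beta|\geq\Lambda^{-O(1)}$. For each
variable $z_v$ we choose $\beta_v+1$ nodes. For $x$ they are equally spaced
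over $[1,\frac32]$. For the $u_{i,h}$ they are reciprocals of primes in
$\mathcal Q$, no prime being used twice, which is possible since
$|\beta|+kD\leq|\mathcal Q|$. Any two nodes for the same variable differ by
at least $\log^{-4}N$. Let $\delta$ be the divided difference of $\Phi$
with respect to all variables at these nodes. It is a linear combination of
values to which (\ref{eq:Phivalue}) applies, and the moduli of the
coefficients have sum at most
$\prod_v(\beta_v+1)(\log N)^{4\beta_v}\leq\Lambda^{O(1)}$.

On the other hand, the divided difference of $z_v^{\gamma_v}$ is zero for
$\gamma_v<\beta_v$, and otherwise it is the complete homogeneous symmetric
polynomial of degree $\gamma_v-\beta_v$ in the nodes. As
$|\Phi_\gamma|\leq|\Phi_\beta|(\log N)^{|\beta|-|\gamma|}$, we get
\[
|\delta-\Phi_\beta|\leq|\Phi_\beta|
\bigg(\prod_\zeta\Big(1-\frac{\zeta}{\log N}\Big)^{-1}-1\bigg)
\leq\frac{|\Phi_\beta|}2,
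\]
where $\zeta$ runs over all the nodes, which lie in $(0,\frac32]$ and are
$O(\log N/\log\log N)$ in number. Hence
$M(F)\geq\Lambda^{-O(1)}-\Lambda^{O(1)}N^{-1/2}$. This implies
(\ref{eq:max}) if $c_1$ is small and $N_1$ is large.

We turn to (b). Fix $D$, and suppose that (\ref{eq:max}) fails for
polynomials $F_N$ along a sequence $N\to\infty$. We may assume that $F_N$
converges to some $F\neq 0$. We use the following consequence of the
fundamental lemma of the sieve \cite[Theorem 2.5]{HR}. There is an integer
$\kappa=\kappa(D)$ such that, if $z$ is large and at most $\min(D,q-1)$
residue classes are removed modulo each prime $q<z$, then every interval of
length $z^\kappa$ still contains an integer.

Let $\xi\in[1,\frac32]$, and let $m_1,\ldots,m_D$ be pairwise coprime
squarefree integers which are coprime to $D!$. The conditions $D!^2|n$ and
$n+h\equiv hm_h\pmod{m_h^2}$, $1\leq h\leq D$, define a residue class
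modulo $A'=(D!\,m_1\cdots m_D)^2$. In this class the integers
$\ell_h=(n+h)/(hm_h)$ are coprime to $A'$. Sifting by the primes
$q\nmid A'$, we find for large $N$ a member $n\in[N,2N]$ of the class, with
$n/N\to\xi$, such that no $\ell_h$ has a prime factor below
$N^{1/(2\kappa)}$. Then each $\ell_h$ has at most $2\kappa$ prime factors,
counted with multiplicity. So $\sigma_0(\ell_h)\leq 4^\kappa$, and
$\sigma_{-j}(\ell_h)\to 1$ for $j\geq 1$.

For $\mathbf b\in\{1,\ldots,4^\kappa\}^D$ let $F_{\mathbf b}$ be $F$ with
each $y_{0,h}$ replaced by $b_hy_{0,h}$. We pass to a subsequence on which
the numbers $\sigma_0(\ell_h)$ are constant, and let $N\to\infty$. It
follows that the non-zero polynomial
$\tilde F=\prod_{\mathbf b}F_{\mathbf b}$, which does not depend on $\xi$
or the $m_h$, vanishes at $(\xi,(\sigma_{-j}(m_h))_{j,h})$. Now let $m_h$
have $\omega_h\geq k$ prime factors, and let all but $k$ of them tend to
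infinity. We find that $\tilde F$ vanishes at
\[
x=\xi,\qquad y_{0,h}=2^{\omega_h},\qquad
y_{j,h}=\psi_j(1/q_{1,h},\ldots,1/q_{k,h})\quad(j\geq 1)
\]
for all $\xi\in[1,\frac32]$, all $\omega_h\geq k$, and all distinct primes
$q_{i,h}>D$. We let the $q_{i,h}$ range over disjoint infinite sets. A
polynomial vanishing on a product of infinite sets is zero, so $\tilde F$
becomes identically zero on substituting
$y_{j,h}=\psi_j(u_{1,h},\ldots,u_{k,h})$ for $j\geq1$. The image of $\psi$
contains $\mathcal D$, hence $\tilde F=0$, a contradiction.
\end{proof}

We return to the theorem. Put $J=\{0,\ldots,k\}$ for the first part and
$J=\{1,\ldots,k\}$ for the second. Set
\[
P=\lceil\exp(1000k^3)\rceil,\qquad s=P-1.
\]
Let $H$ be a multiple of $P!$ which is sufficiently large in terms of $k$,
in particular $H\geq kP$, and set
\[
K=30k^3H,\qquad L=6PH,\qquad D=3P^2L.
\]
Let $N$ be an integer such that $D$, $N$, $J$ satisfy the hypothesis of
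Lemma~\ref{lem:indep}, and such that
\begin{equation}
\label{eq:hyp}
H\leq\log N,\qquad B^{2P}\leq N^H.
\end{equation}
We shall show that
\begin{equation}
\label{eq:goal}
\|S(Q)\|\geq e^{-N^2},
\end{equation}
and choose $H$ and $N$ afterwards. Since $H$ is large and $N\geq e^H$,
every factor $H^{O(H)}N^{O(1)}$ which appears below is at most $N^H$.

For $m\geq 1$ consider the tail
\[
T(m)=\sum_{i\geq 1}\frac{Q[m+i]}{(m+1)\cdots(m+i)}.
\]
We have
\begin{equation}
\label{eq:tail}
T(m)\equiv m!\,S(Q)\pmod 1,\qquad |T(m)|\ll Bm^{O(1)}.
\end{equation}
From now on $p$ runs over all integers, prime or not, with
$1\leq p\leq P$. For $i\geq 1$ let $Q_{p,i}$ arise from $p^kQ$ by
substituting
\[
x=X/p+i,\qquad y_{j,h}=\sigma_j(i+h)\,a_{j,p(i+h)}.
\]
This is an integral polynomial in $X$ and the $a_{j,h}$ of total degree at
most $k$. If $D!^2|n$, $i\leq L$ and $0\leq h\leq k$, then $p(i+h)\leq D$,
and $n/p+i+h$ is the product of the coprime integers $i+h$ and
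$1+n/(p(i+h))$. Therefore
\begin{equation}
\label{eq:dilate}
Q_{p,i}(n,a(n))=p^kQ[n/p+i]\qquad(1\leq i\leq L).
\end{equation}
Put $H_p=H/p$ and $w_p(m,i)=\prod_{m<l\leq i}\frac p{X+pl}$. With further
variables $Z_1,\ldots,Z_P$ define, for $0\leq m\leq H_p$,
\[
T_{p,m}=\sum_{m<i\leq H_p}w_p(m,i)Q_{p,i}+w_p(m,H_p)Z_p.
\]
By (\ref{eq:dilate}), $T_{p,m}$ takes the value $p^kT(n/p+m)$ at
\begin{equation}
\label{eq:point}
X=n,\qquad a=a(n),\qquad Z_p=p^kT(n/p+H_p).
\end{equation}

The $T_{p,m}$ involve only the $a_{j,h}$ with $j\in J$ and
$1\leq h\leq 2H$. We call these the {\em near} variables. Their number is
$V=2H|J|\leq 4kH$, whereas there are more than $H\log P$ tails $T_{p,m}$.
The next lemma exploits this excess. Put $r=3kV\leq 12k^2H$. For a
polynomial with coefficients in $\Q(X)$ let $\deg_X$ denote the largest
degree of a coefficient, where a quotient $f/g$ has degree $\deg f-\deg g$,
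and $\deg_X0=-\infty$. This degree is additive on products, and it is not
increased by differentiation with respect to any $a_{j,h}$.

\begin{Lem}
\label{lem:aux}
There is a non-zero element of $\Q(X)[a,Z]$ of the form
\begin{equation}
\label{eq:R}
R=\sum c(\alpha,\mathbf p,\mathbf m)\,a^\alpha\,
T_{p_1,m_1}\cdots T_{p_s,m_s}
\end{equation}
with $\deg_XR\leq-K$. Here the $a^\alpha$ are monomials of degree at most
$r$ in the near variables, and the $c(\alpha,\mathbf p,\mathbf m)$ are
integers whose moduli have sum at most $B^sH^{O(H)}$.
\end{Lem}

\begin{proof}
There are $E_d=\binom{P-1+d}{d}$ monomials of degree $d$ in $Z$, and
$\Gamma_d=\binom{V+d}{d}$ monomials of degree at most $d$ in the near
variables. Let $s_1,\ldots,s_P$ be non-negative integers with sum $s$, and
let $t$ be an integer with $0\leq t\leq\sum_ps_pH_p$. For each such choice
we select one product $T_{p_1,m_1}\cdots T_{p_s,m_s}$ in which each $p$
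occurs $s_p$ times as a first index, and for which
$\sum_i(H_{p_i}-m_i)=t$. The part of this product of degree $s$ in $Z$ is
$Z_1^{s_1}\cdots Z_P^{s_P}$ times an element of $\Q(X)$ of degree exactly
$-t$. Hence the selected products, multiplied by the $\Gamma_r$ monomials
$a^\alpha$, are linearly independent over $\Q$. We look for $R$ among their
linear combinations. By symmetry the mean value of $s_p$ is
$s/P\geq\frac12$, so the number $\nu$ of unknown coefficients satisfies
\[
\tfrac12E_s\Gamma_rH\log P\leq\nu\leq e^{O(H)}.
\]

We expand these $\nu$ functions in descending powers of $X$, using
$p/(X+pl)=p\sum_{i\geq0}(-pl)^iX^{-i-1}$. No power above $X^{ks}$ occurs,
and the coefficients are integral polynomials in $a$ and $Z$. Any monomial
of degree $s-i$ in $Z$ which occurs has degree at most $r+ki$ in $a$. Now
\[
\frac{E_{d-1}}{E_d}=\frac d{P-1+d}\leq\frac12\quad(1\leq d\leq s),\qquad
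\frac{\Gamma_{d+1}}{\Gamma_d}=1+\frac V{d+1}\leq 1+\frac1{3k}\quad(d\geq r).
\]
So the number of monomials in $a$ and $Z$ that can occur is at most
\[
\sum_{i=0}^sE_{s-i}\Gamma_{r+ki}\leq
E_s\Gamma_r\sum_{i\geq 0}\Big(\frac{e^{1/3}}2\Big)^i\leq 4E_s\Gamma_r.
\]
The condition $\deg_XR\leq-K$ thus amounts to at most
\[
4(K+ks)E_s\Gamma_r\leq 240k^3HE_s\Gamma_r\leq\nu/2
\]
homogeneous linear equations with integral coefficients.

For $|X|=2H$ and $m\leq i\leq H_p$ we have $|w_p(m,i)|\leq 1$. If also
$|a_{j,h}|=|Z_p|=1$, each of our $\nu$ functions is therefore bounded by
$B^sH^{O(1)}$. Their poles lie in $|X|\leq H$, so by Cauchy's inequalities
the coefficients of the equations are bounded by some
$\Omega\leq B^sH^{O(1)}(2H)^K$, $\Omega\geq1$. By Siegel's lemma, a system
of at most $\nu/2$ such equations in $\nu$ unknowns has a non-zero integral
solution with entries of modulus at most $\nu\Omega$. By the linear
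independence shown above, this solution gives $R\neq 0$.
\end{proof}

We next replace the variables $Z_p$ by long initial segments of the series
which they represent. Let $R^*\in\Q(X)[a]$ arise from $R$ by substituting
for $Z_p$ the sum
\[
Z_p^*=\sum_{H_p<i\leq L}w_p(H_p,i)Q_{p,i}.
\]
It is here that we use that $Q$ is reduced and not constant.

\begin{Lem}
\label{lem:zero}
We have $R^*\neq 0$ and $\deg_XR^*\geq-4sH$.
\end{Lem}

\begin{proof}
Fix $j$ such that $y_{j,0}$ occurs in $Q$. Put $v=2H+1$, and let
$\partial_p$ be the derivative with respect to $a_{j,pv}$, which is not a
near variable. All variables $a$ in $Z^*_{p'}$ have second index divisible
by $p'$, and $v$ is coprime to $P!$. Hence
\begin{equation}
\label{eq:triang}
\partial_pZ^*_{p'}=0\qquad(p<p'\leq P).
\end{equation}
Since $Q$ is reduced, in every non-constant monomial in $a$ which occurs in
$Q_{p,i}$ the least second index is exactly $pi$. So such monomials
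belonging to different $i$ cannot cancel in $Z_p^*$. The variable
$a_{j,pv}$ occurs in $Q_{p,v}$, and $H_p<v\leq L$, thus
$\partial_pZ_p^*\neq 0$. This variable does not occur in $Q_{p,i}$ for
$i>v$, so $\partial_pZ_p^*$ is a non-zero polynomial divided by
$\prod_{H_p<l\leq v}(X+pl)$. Therefore
\begin{equation}
\label{eq:diag}
\deg_X\partial_pZ_p^*\geq-3H.
\end{equation}

We claim that if $\Psi\neq 0$ is an integral polynomial in $X$, $Z$ and the
near variables, of degree at most $t$ in $Z$, then
$\deg_X\Psi(Z^*)\geq-3tH$. This is clear if $\Psi$ is free of $Z$.
Otherwise let $p$ be minimal such that $Z_p$ occurs in $\Psi$. By
(\ref{eq:triang}),
\[
\partial_p\big(\Psi(Z^*)\big)
=\frac{\partial\Psi}{\partial Z_p}(Z^*)\cdot\partial_pZ_p^*,
\]
and the claim follows from (\ref{eq:diag}) by induction on $t$. The lemma
is the case $\Psi=R\prod_{h=1}^H(X+h)^s$, $t=s$.
\end{proof}

Under the substitution $Z=Z^*$ the function $T_{p,m}$ becomes
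$\sum_{m<i\leq L}w_p(m,i)Q_{p,i}$. Hence
\[
G=R^*\prod_{h=1}^{2PL}(X+h)^s
\]
is an integral polynomial of total degree at most $r+s(2PL+k)\leq D$, and
it involves only variables $a_{j,h}$ with $j\in J$ and
$h\leq P(L+k)\leq D$. By Lemma~\ref{lem:zero} it is not zero, and its
degree in $X$ is at least $2PLs-4sH$. Lemma~\ref{lem:indep} now yields an
$n\in[N,2N]$ with $D!^2|n$ and
\begin{equation}
\label{eq:lower}
|R^*(n,a(n))|\geq\frac{N^{2PLs-4sH-1}}{(3N)^{2PLs}}\geq 2N^{-4PH}.
\end{equation}
We fix this $n$. With the coefficients from (\ref{eq:R}), let
\[
\Theta(\mathbf t)=\sum c(\alpha,\mathbf p,\mathbf m)\,a(n)^\alpha\,
t_{p_1,m_1}\cdots t_{p_s,m_s}.
\]
This is an integral polynomial in variables $t_{p,m}$. Let $\mathbf t^0$ be
the point with coordinates $p^kT(n/p+m)$, so that $\Theta(\mathbf t^0)$ is
the value of $R$ at (\ref{eq:point}).

We first show that $\Theta(\mathbf t^0)$ is small. We have
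$a_{j,h}(n)\leq N^{2k}$, and so $a(n)^\alpha\leq N^{24k^3H}$. Keep $a$ and
$Z$ at their values in (\ref{eq:point}), and let $X$ vary. By
Lemma~\ref{lem:aux} the function $X^KR$ is holomorphic on $|X|\geq 2H$,
including the point at infinity. On the circle $|X|=2H$ we have
$|T_{p,m}|\leq BN^{O(1)}$, by (\ref{eq:tail}). The maximum principle and
(\ref{eq:hyp}) give
\begin{equation}
\label{eq:upper}
|\Theta(\mathbf t^0)|\leq
\Big(\frac{2H}N\Big)^KB^{2s}H^{O(H)}N^{24k^3H+O(1)}
\leq N^{-K+24k^3H+2H}\leq\frac12.
\end{equation}
The same bounds for the coefficients of $\Theta$, together with
$|t^0_{p,m}|\leq BN^{O(1)}$, show that if $\mathbf t$ differs from
$\mathbf t^0$ by at most $\eta\leq 1$ in each coordinate, then
\begin{equation}
\label{eq:lip}
|\Theta(\mathbf t)-\Theta(\mathbf t^0)|\leq\eta N^{24k^3H+2H}
\leq\eta N^{PH}.
\end{equation}

We apply (\ref{eq:lip}) twice. First let $t_{p,m}$ be the value of
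$\sum_{m<i\leq L}w_p(m,i)Q_{p,i}$ at $(n,a(n))$, so that
$\Theta(\mathbf t)=R^*(n,a(n))$. By (\ref{eq:dilate}), the difference
$t^0_{p,m}-t_{p,m}$ is $p^kT(n/p+L)$ times the value of $w_p(m,L)$ at $n$.
We may thus take
\[
\eta\leq(P/N)^{L-H}BN^{O(1)}\leq N^{-L+3H}\leq N^{-5PH}.
\]
From (\ref{eq:lower}) and (\ref{eq:lip}) we get
$|\Theta(\mathbf t^0)|\geq N^{-4PH}$, and by (\ref{eq:upper}) this means
that
\[
\|\Theta(\mathbf t^0)\|\geq N^{-4PH}.
\]
Next let $t_{p,m}$ be an integer nearest to $t^0_{p,m}$. Then
$\Theta(\mathbf t)$ is an integer, so (\ref{eq:lip}) and (\ref{eq:tail})
imply
\[
N^{-5PH}\leq\max_{p,m}\|p^kT(n/p+m)\|\leq P^k(3N)!\,\|S(Q)\|.
\]
As $H\leq\log N$ and $N$ is large, (\ref{eq:goal}) follows.

It remains to choose the parameters. For the first part of the theorem we
fix $H$, and take $N$ so large that (\ref{eq:hyp}) and condition (b) hold.
Then (\ref{eq:goal}) shows that $S(Q)$ is not an integer. The same applies
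to $bQ$ for every integer $b\geq 1$, so $S(Q)$ is irrational.

For the second part let $C_1$ be a large constant, and put
\[
N=\Big\lceil\exp\big(C_1\sqrt{\log B\,\log\log B}\,\big)\Big\rceil.
\]
Let $H$ be the largest multiple of $P!$ for which
$D=18P^3H\leq c_1\log N/\log\log N$. Since $\log\log B\geq 1$, both $N$ and
$H$ are large if $C_1$ is large in terms of $k$, and condition (a) holds.
Moreover $\log\log N\leq(1+\log 2C_1)\log\log B$, so
\[
H\log N\gg\frac{\log^2N}{\log\log N}\geq\frac{C_1^2}{1+\log 2C_1}\log B,
\]
with an implied constant independent of $C_1$. Hence (\ref{eq:hyp}) holds
for an effective $C_1=C_1(k)$, and (\ref{eq:goal}) gives the asserted bound
with $C=3C_1$.
\end{proof}

We finally explain why the argument stops short of a finite irrationality
exponent. It needs $D\gg\log B/\log N$. On the other hand, the conclusion
of Lemma~\ref{lem:indep} is false as soon as $2^D>N+1$, whatever congruence
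is imposed on $n$, since there are then more monomials than integers in
$[N,2N]$. A sharper form of that lemma could therefore at best remove the
factor $\log\log B$ from the theorem.

\end{document}
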